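\documentclass[reqno,twoside,11pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb, amsthm}

\newcommand{\sym}{\mathrm{sym}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[The exponent $1/2$ in codimension $d-1$]
{The Nash--Kuiper theorem up to the exponent $1/2$ in codimension $d-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{AMS classification: 53C42, 35J96, 53A07}

\begin{abstract}
We prove that a strictly short immersion or embedding of a closed Riemannian manifold of dimension $d\geq 3$ into $\R^{2d-1}$ is a uniform limit of isometric ones of class $\mathcal{C}^{1,\alpha}$, for every $\alpha<1/2$. In every codimension $2\leq k\leq d-1$ we obtain the range $\alpha<(k+1)/(3d-k-1)$. This exceeds the Onsager exponent $1/3$ as soon as $k+1>3d/4$. For metrics of class $\mathcal{C}^{0,\beta}$ with $\beta\leq 1$, K\"all\'en's optimal exponent $\beta/2$ is reached in Whitney's immersion dimension $2d-1$. The same exponents hold for the Monge--Amp\`ere system.
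\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

This paper concerns the H\"older regularity in the Nash--Kuiper theorem when the codimension $k$ is smaller than the dimension $d$. For $d\geq 3$ and $k\geq 2$, we set:
\begin{equation}\label{exponent}
m\doteq\min\{k+1,d\},\qquad \alpha(d,k)\doteq\frac{m}{3d-m}.
\end{equation}
In particular $\alpha(d,d-1)=1/2$ in every dimension. Our main result is:

\begin{theorem}\label{th_final}
Let $M$ be a smooth closed manifold of dimension $d\geq 3$, with a Riemannian metric $g$ of class $\mathcal{C}^{0,\beta}$, $\beta\in(0,1]$. Let $k\geq 2$ and let $\underline u\in\mathcal{C}^1(M,\R^{d+k})$ be an immersion with $\underline u^*e<g$, where $e$ is the Euclidean metric. Then, for every $\epsilon>0$ and every exponent:
\begin{equation}\label{range}
0<\alpha<\min\Big\{\frac{\beta}{2},\,\alpha(d,k)\Big\},
\end{equation}
there exists $u\in\mathcal{C}^{1,\alpha}(M,\R^{d+k})$ such that:
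$$u^*e=g\quad\mbox{ and }\quad\|u-\underline u\|_0\leq\epsilon.$$
If $\underline u$ is an embedding, then $u$ can be chosen to be an embedding.
\end{theorem}

\noindent Any immersion of $M$ becomes strictly short after a homothety. The theorems of Whitney \cite{Whitney}, Wall \cite{Wall} and Cohen \cite{Cohen} provide smooth immersions or embeddings into the three target spaces below, and so we get:

\begin{corollary}\label{cor_whitney}
Let $(M,g)$ be as in Theorem \ref{th_final}, and let $\alpha<\beta/2$.
\begin{itemize}
\item[(i)] There is a $\mathcal{C}^{1,\alpha}$ isometric immersion of $(M,g)$ into $\R^{2d-1}$.
\item[(ii)] If $d=3$, there is a $\mathcal{C}^{1,\alpha}$ isometric embedding of $(M,g)$ into $\R^5$.
\item[(iii)] Let $d\geq 4$ and let $a$ be the number of ones in the binary expansion of $d$. If also $\alpha<\frac{d-a+1}{2d+a-1}$, there is a $\mathcal{C}^{1,\alpha}$ isometric immersion of $(M,g)$ into $\R^{2d-a}$.
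\end{itemize}
\end{corollary}

\noindent For topological reasons, the target dimension cannot be lowered in (ii), in (iii), or in (i) when $d$ is a power of $2$. The bound $\beta/2$ cannot be raised for generic metrics of class $\mathcal{C}^{0,\beta}$, in any codimension \cite{Kallen}. The last threshold in (iii) is $1/2-O(d^{-1}\log d)$.

\medskip

\noindent The construction is carried out for the von K\'arm\'an system, which is the weak form of the Monge--Amp\`ere system of \cite{lew_conv}. It therefore also gives:

\begin{theorem}\label{th_MA}
Let $\omega\subset\R^d$ be open and bounded, with $d\geq 3$, and let $k\geq 2$. Assume that $v\in\mathcal{C}^1(\bar\omega,\R^k)$, $w\in\mathcal{C}^1(\bar\omega,\R^d)$ and $A\in\mathcal{C}^{0,\beta}(\bar\omega,\R^{d\times d}_\sym)$ satisfy $\frac12(\nabla v)^T\nabla v+\sym\nabla w<A$ in $\bar\omega$. Then, for every $\alpha$ as in (\ref{range}), the pair $(v,w)$ is a uniform limit of pairs $(\tilde v,\tilde w)$ of class $\mathcal{C}^{1,\alpha}(\bar\omega)$ solving:
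$$\frac12(\nabla\tilde v)^T\nabla\tilde v+\sym\nabla\tilde w=A\quad\mbox{ in }\;\bar\omega.$$
\end{theorem}

\subsection{Comparison with the literature}

Write $d_*=d(d+1)/2$. The case $\alpha=0$ of Theorem \ref{th_final} is due to Nash \cite{Nash1} and Kuiper \cite{Kuiper}. In codimension one, the local range $\alpha<1/(1+2d_*)$ announced by Borisov was established by Conti, De Lellis and Sz\'ekelyhidi \cite{CDS}. For surfaces it was raised to $1/5$ in \cite{DIS}, and both ranges were extended to closed manifolds in \cite{CaoSze2022}. Cao, Hirsch and Inauen \cite{CHI2} reached $1/(d^2-d+1)$, which is $1/3$ for surfaces, and Inauen \cite{In2026} reached $1/(2d-1)$. The values $1/3$ and $1/2$ have both been proposed as the threshold between flexibility and rigidity; see \cite[Question 36]{Gromov} and the discussion in \cite{In2026}.

\medskip

\noindent In codimension $k=d$, Cao and Sz\'ekelyhidi \cite{CaoSz2025} obtained the exponent $1/(d+2)$, and Zhao \cite{Zhao} obtained $1/(d+1)$. For general $k$, the exponent $1/(1+2d_*/k)$ is due to Lewicka \cite{lew_conv} for the Monge--Amp\`ere system, and to Lewicka and Li \cite{LL} for isometric immersions. For $k\leq d$, all these exponents are of order $1/d$.

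\medskip

\noindent Every $\alpha<1$ is attainable in large codimension, by K\"all\'en's theorem \cite{Kallen}, and for $d=k=2$ by \cite{in_lew2, lew_full}. The starting point of the present work is the paper of Cao, Hirsch, Inauen and Lewicka \cite{CHIL}. It reaches every $\alpha<1$ in codimension $d_*-d+1$ locally, and in codimension $(d+1)d_*-d+1$ on closed manifolds. The survey tables in \cite{in_lew3} show that exponents bounded away from zero have required a codimension at least quadratic in $d$. Theorem \ref{th_final} gives such exponents whenever $k/d$ is bounded below, with no additional codimension on closed manifolds. For $2\leq k\leq d$ it improves all the ranges quoted above. For instance, in the case $d=3$, $k=2$ the exponent rises from $1/5$ to $1/2$.

\medskip

\noindent We do not determine the threshold for smooth metrics, and we do not claim that $\alpha(d,k)$ is optimal for them. Nothing is proved here in codimension one, and for $k+1\leq 3d/4$ our exponent does not exceed $1/3$.

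\subsection{Overview of the strategy of proofs}

Given symmetric matrix fields $B=(B^1,\ldots,B^k)$, define:
$$\Q_B(v,w)\doteq(\nabla v)^T\nabla v+\sym\nabla w+\sum_{a=1}^k v^aB^a.$$
To leading order, this is the change of the induced metric under a normal displacement $v$ and a tangential displacement $w$, where $B$ is a multiple of the second fundamental form. Reducing the isometric immersion system to such a model is an idea of Inauen and Lewicka \cite{in_lew3}. The core of the paper is the following \emph{stage}. Below, $r_0\doteq 1/(8d)$ and $|\cdot|$ is the largest absolute value of an entry.

\begin{theorem}\label{thm_stage}
Let $\gamma>\gamma_0\doteq\frac{3d}{2m}-1$. There is an integer $N_0$ such that, for every $C_0$ and every sufficiently large $K$, the following holds. Let $D,B^1,\ldots,B^k$ be smooth symmetric matrix fields on an open set $U\subset\R^d$, with:
$$\|D-\Id\|_0\leq r_0,\qquad\|D\|_{N_0}+\|B\|_{N_0}\leq C_0.$$
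Then there exist smooth $v:U\to\R^k$ and $w:U\to\R^d$ such that:
$$\|D-\Q_B(v,w)\|_0\leq\frac1K,\qquad\|\nabla^2v\|_0\leq K^\gamma,\qquad\|v\|_0\leq 1,\qquad\|v\|_2+\|w\|_2\leq C_K.$$
Neither $C_K$ nor the threshold for $K$ depends on $U$.
\end{theorem}

\noindent Note that $1/(1+2\gamma_0)=\alpha(d,k)$. The only building block is Lemma \ref{lem_row}. It uses one normal direction to remove one row of the defect, and it is invariant under rescaling each coordinate separately. Removing a row through integration by parts goes back to \cite{CHI2, In2026}. We apply the lemma in two different regimes.

\medskip

\noindent In the first regime, a normal direction is \emph{dedicated} to one row. Its corrugations are almost parallel to one axis, and their amplitude is much larger than the entries they remove. An error of size $E$ and frequency $\mu$ is then replaced by one of size $E\mu/\lambda$ and frequency $\lambda$, which is the scaling of the exponent $1/2$. Keeping the direction of oscillation fixed within a normal direction, so that successive corrugations interact weakly, is a key idea of \cite{CHIL}.

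\medskip

\noindent In the second regime, three rows \emph{share} two normal directions. The rows are treated cyclically and the normals alternately; staggered use of the normals appears in \cite{lew_conv}. Each corrugation then meets only curvature that is at least two steps old, and the exponent is again $1/2$.

\medskip

\noindent The two processes create errors for each other, and each exchange loses a fixed power of the large parameter. We make the ratio $\lambda/\mu$ in the first regime so large that its errors can be set aside for many steps of the second. The loss is then spread over these steps and becomes negligible. In this way $k$ normals treat $k+1$ rows at once. When $k+1<d$, the rows take turns.

\medskip

\noindent To pass to closed manifolds, we use Ostrand's covering theorem in place of the induction over skeleta in \cite{CaoSze2022}. Each stage acts on disjoint coordinate patches, and each point is missed by only a small fraction of the stages.

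\subsection{Organization of the paper and notation}

Section \ref{sec_step} contains the building blocks, and Theorem \ref{thm_stage} is proved in Section \ref{sec_stage}. Theorems \ref{th_final} and \ref{th_MA} are deduced in Sections \ref{sec_NK} and \ref{sec_MA}.

\medskip

\noindent We write $\|f\|_j$ for the $\mathcal{C}^j$ norm. Functions of class $\mathcal{C}^1(\bar\omega)$ or $\mathcal{C}^{j,\alpha}(\bar\omega)$ are restrictions of such functions on $\R^d$. Inequalities between vectors in $(0,\infty)^d$ are understood componentwise, and $\one=(1,\ldots,1)$. By the \emph{row} $l$ of a symmetric matrix we mean all entries with at least one index equal to $l$.

\section{The preparatory statements}\label{sec_step}

We first recall the convolution estimates of \cite{CDS}.

\begin{lemma}\label{lem_stima}
Let $f^\flat$ be the convolution of $f$ with a standard radial mollifier at scale $1/\lambda$. For all $j\geq 0$ there holds:
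\begin{align*}
&|\nabla^jf^\flat|\leq C\lambda^j\|f\|_0,\qquad|f-f^\flat|\leq C\min\big\{\lambda^{-\beta}\|f\|_{0,\beta},\;\lambda^{-1}\|\nabla f\|_0,\;\lambda^{-2}\|\nabla^2f\|_0\big\},\\
&\big|\nabla^j\big((f_1f_2)^\flat-f_1^\flat f_2^\flat\big)\big|\leq C\lambda^{j-2}\|\nabla f_1\|_0\|\nabla f_2\|_0,
\end{align*}
where the norms are taken on the ball of radius $1/\lambda$ around the point considered.
\end{lemma}

\noindent In this section and the next, $L$ is a large parameter, and all amplitudes and frequencies are fixed real powers of $L$. For $c>0$ and $s,\Lambda\in(0,\infty)^d$ we write:
\begin{align*}
&f\in\Sc(c,\Lambda)\quad\mbox{if}\quad|\partial^\nu f|\leq C_\nu\,c\,\Lambda^\nu\;\mbox{ for all multi-indices }\nu,\\
&T\in\T(s,\Lambda)\quad\mbox{if $T$ is a symmetric matrix field with}\;\;T_{ij}\in\Sc(s_is_j,\Lambda),
\end{align*}
with constants $C_\nu$ independent of $L$. Both classes increase with their arguments. Note that:
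\begin{equation}\label{hess}
v\in\Sc(h,\Lambda)\quad\mbox{implies}\quad\nabla^2v\in\T(h^{1/2}\Lambda,\Lambda).
\end{equation}
All statements are asserted for large $L$. Each construction consists of finitely many pointwise operations and differentiations. Hence the threshold for $L$, and each constant in a conclusion, depend only on $d$, $k$, the exponents, and finitely many constants in the hypotheses. They do not depend on the domain. For the same reason, each derivative of each field we construct is bounded by a power of $L$. This is the only estimate that we shall need for $w$.

\medskip

\noindent We use two identities. The first one describes how perturbations are added:
\begin{equation}\label{add}
\Q_B\Big(v+v',\;w+w'-2\sum_av'^a\nabla v^a\Big)=\Q_B(v,w)+\Q_{B-2\nabla^2v}(v',w').
\end{equation}
The second one is the \emph{rescaling with height $h$ and frequency $\Lambda$}. If $y_i=\Lambda_ix_i$, and:
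$$v=h\tilde v(y),\qquad w_i=h^2\Lambda_i\tilde w_i(y),\qquad B_{ij}=h\Lambda_i\Lambda_j\tilde B_{ij}(y),$$
then:
\begin{equation}\label{scale}
\Q_B(v,w)_{ij}=h^2\Lambda_i\Lambda_j\,\Q_{\tilde B}(\tilde v,\tilde w)_{ij}(y).
\end{equation}
We call $h\Lambda$ the \emph{slope} of the rescaling. Under composition, heights, frequencies and slopes multiply. In the next two lemmas $v$ is scalar and $B$ is a single matrix field.

\begin{lemma}\label{lem_row}
Fix an index $l$, a height $h$, a frequency $\Lambda$, and $\tau\leq 1/L$. Let $\Lambda'$ and $\Lambda''$ be obtained from $\Lambda$ by multiplying its $l$-th entry by $\tau$ and by $1/L$, respectively. Assume that $E$ vanishes outside the row $l$, and that:
$$LE\in\T(h\Lambda,\Lambda'),\qquad B\in\T(h^{1/2}\Lambda,\Lambda'').$$
Then there exist $v\in\Sc(h,\Lambda)$ and $w$ such that:
$$\Q_B(v,w)=(h\Lambda_l)^2e_l\otimes e_l+E+R,\qquad R\in\T(h\Lambda',\Lambda).$$
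\end{lemma}

\begin{proof}
By (\ref{scale}) we may assume $h=1$ and $\Lambda=\one$. Enumerate the vectors $e_l\pm e_i$, $i\neq l$, as $\xi_n$ with $n=1\ldots 2d-2$. For $\xi_n=e_l\pm e_i$ set:
$$A_n\doteq\Big(\frac{1+E_{ll}}{2d-2}\pm\frac{E_{li}}2\Big)^{1/2}.$$
Since $E=O(1/L)$, we have $A_n\in\Sc(1,\Lambda')$. The row $l$ of $\sum_nA_n^2\,\xi_n\otimes\xi_n$ is that of $e_l\otimes e_l+E$. Define:
$$v\doteq\sum_n\frac{\sqrt2}nA_n\sin\big(n\langle\xi_n,x\rangle\big).$$
Expanding the products, we get:
\begin{equation}\label{expand}
\nabla v\otimes\nabla v+vB=\sum_nA_n^2\,\xi_n\otimes\xi_n+\sum_n\frac1{n^2}\nabla A_n\otimes\nabla A_n+O.
\end{equation}
Here each entry of $O$ is a finite sum of terms $c\,e^{\mathrm{i}\langle\zeta,x\rangle}$ with $c\in\Sc(1,\Lambda'')$. The $l$-th entry of each $\zeta$ is $\pm n$, $\pm2n$, or $\pm n\pm n'$ with $n\neq n'$, so it is a nonzero integer. Call such sums \emph{oscillatory}; their derivatives are again oscillatory.

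Choose $N$ with $L^{-N}\leq\tau^2$, and define termwise:
$$I\big(c\,e^{\mathrm{i}\langle\zeta,x\rangle}\big)\doteq\sum_{j=0}^{N-1}\frac{(-1)^j\partial_l^jc}{(\mathrm{i}\zeta_l)^{j+1}}\,e^{\mathrm{i}\langle\zeta,x\rangle}.$$
If $f$ is real and oscillatory then so is $I(f)$. The sum defining $\partial_lI(f)$ telescopes, which gives $\partial_lI(f)-f\in\Sc(\tau^2,\one)$. Put:
$$w_l\doteq-I(O_{ll}),\qquad w_i\doteq-I(2O_{li}+\partial_iw_l)\quad\mbox{ for }i\neq l.$$
Then the row $l$ of $O+\sym\nabla w$ belongs to $\Sc(\tau^2,\one)$. Moreover $\partial_lA_n\in\Sc(\tau,\one)$. Thus (\ref{expand}) yields $R_{ll}\in\Sc(\tau^2,\one)$ and $R_{li}\in\Sc(\tau,\one)$ for $i\neq l$. All other entries of $R$ belong to $\Sc(1,\one)$, as claimed.
\end{proof}

\noindent The last lemma is the classical Nash--Kuiper step. We only use it to start the construction.

\begin{lemma}\label{lem_start}
Let $D,B\in\T(\one,\one)$ with $|D-\Id|\leq 2r_0$, and let $\eta\leq 1/L$. Put $\lambda_*=\eta^{-2d^2}$. There exist $v,w$ such that:
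$$D-\Q_B(v,w)\in\Sc(\eta^2,\lambda_*\one),\qquad\nabla^2v\in\Sc(\lambda_*,\lambda_*\one),\qquad|v|\leq C\eta^2.$$
\end{lemma}

\begin{proof}
We decompose:
$$D=\sum_{i<j}\sum_\pm\Big(\frac1{4d}\pm\frac{D_{ij}}2\Big)(e_i\pm e_j)\otimes(e_i\pm e_j)+\sum_i\Big(D_{ii}-\frac{d-1}{2d}\Big)e_i\otimes e_i.$$
All coefficients are at least $r_0$. So $D=\sum_{n=1}^{d^2}a_n^2\,\xi_n\otimes\xi_n$ with $a_n\in\Sc(1,\one)$ and constant vectors $\xi_n$. Let $\lambda_n=\eta^{-2n}$ and add successively, in the sense of (\ref{add}), the pairs:
$$v_n=\frac{\sqrt2\,a_n}{\lambda_n}\sin\big(\lambda_n\langle\xi_n,x\rangle\big),\qquad w_n=-\frac{a_n^2}{2\lambda_n}\sin\big(2\lambda_n\langle\xi_n,x\rangle\big)\xi_n.$$
At the $n$-th step, the current field $B_n=B-2\sum_{j<n}\nabla^2v_j$ is in $\Sc(\lambda_{n-1},\lambda_{n-1}\one)$. Therefore $\Q_{B_n}(v_n,w_n)-a_n^2\,\xi_n\otimes\xi_n\in\Sc(\lambda_{n-1}/\lambda_n,\lambda_n\one)$, and the lemma follows.
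\end{proof}

\section{The stage construction and a proof of Theorem \ref{thm_stage}}\label{sec_stage}

We call the indices $1,2,3$ \emph{shared}, the indices $4\ldots m$ \emph{dedicated}, and the indices $m+1\ldots d$ \emph{idle}. The last two groups may be empty. The shared rows will use the components $v^1,v^2$. A dedicated row $a$ will use $v^{a-1}$, which is available because $m-1\leq k$.

Fix an integer $p\geq 1$. For integers $j$ define:
\begin{equation}\label{SHF}
S^j_i\doteq\begin{cases}L^{-3pj}&\mbox{if }i\leq m\\1&\mbox{if }i>m,\end{cases}\qquad H_j\doteq L^{-(9p+3)j},\qquad F^j\doteq\frac{S^j}{H_j}.
\end{equation}
When $j$ increases by one, the first $m$ entries of $F^j$ are multiplied by $L^{6p+3}$ and the others by $L^{9p+3}$. In particular, $F^j$ and $H_j^{1/2}F^j$ increase with $j$.

\begin{proposition}\label{prop_pipe}
There is $c=c(p)\geq 1$ such that the following holds for every integer $J\geq 1$. There exists a constant diagonal matrix $\Sigma$ with $|\Sigma|\leq CL^c$ such that, for all symmetric matrix fields:
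$$E\in\Sc(1,L^{-c}\one),\qquad B^1,\ldots,B^k\in\Sc(L^{-c},L^{-c}\one),$$
there are $v,w$ with $|v|\leq C$ and:
\begin{equation}\label{pipe}
\Sigma+E-\Q_B(v,w)\in\T(S^J,L^cF^J),\qquad\nabla^2v^a\in\T(L^cH_J^{1/2}F^J,L^cF^J).
\end{equation}
\end{proposition}

\noindent It is essential that $c$ does not depend on $J$.

\begin{proof}
{\bf 1. (Parameters of the shared rows)} Put $\tau=L^{-3p-1}$. For $q\geq 0$ let $h_q=\tau^q$, and let $l_q\in\{1,2,3\}$ satisfy $l_q\equiv q+1$ modulo $3$. Define $s^0=\one$. Let $s^{q+1}$ be obtained from $s^q$ by multiplying by $L^{-3p}$ the entry $l_q$ and, when $l_q=3$, also all dedicated entries. Thus $s^{3j}=S^j$ and $h_{3j}=H_j$.

Let $\Lambda^q$ be $s^q/h_q$ with the entry $l_q$ multiplied by $L$. Let $(\Lambda^q)'$ be $\Lambda^q$ with the entry $l_q$ multiplied by $\tau$. Finally, set $\Lambda^{-1}=F^{-1}$, where the superscripts are indices. We claim that:
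\begin{align}
&\Lambda^{q-1}\leq(\Lambda^q)'\leq\Lambda^q&&\mbox{for }q\geq 0,\label{mono1}\\
&h_{q-2}^{1/2}\Lambda^{q-2}\leq h_q^{1/2}\Lambda^q&&\mbox{for }q\geq 2.\label{mono2}
\end{align}
For $q=0$, (\ref{mono1}) is immediate. Let $q\geq 1$. If $i=l_q$, then $s_i^{q-1}=s_i^q$ and so $\Lambda_i^{q-1}=\tau s_i^q/h_q\leq\tau\Lambda_i^q$. For every other $i$ we have:
$$\Lambda^{q-1}_i\leq\frac{Ls_i^{q-1}}{h_{q-1}}\leq\frac{L^{3p+1}\tau s^q_i}{h_q}=\Lambda_i^q.$$
To check (\ref{mono2}), observe that each entry of $s^q$ drops at most once in two steps. Hence $h_{q-2}\Lambda^{q-2}\leq Ls^{q-2}\leq\tau^{-1}h_q\Lambda^q$, while $(h_q/h_{q-2})^{1/2}=\tau$.

We also record two consequences of the definitions and of (\ref{mono1}):
\begin{equation}\label{compare}
F^j\leq\Lambda^{3j}\leq\Lambda^{3j+2}\leq F^{j+1}\quad\mbox{ for }j\geq 0,
\end{equation}
and the vector $h_q(\Lambda^q)'$ agrees with $s^{q+1}$ at all non-dedicated indices, and with $s^q$ at the dedicated ones.

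\medskip

{\bf 2. (Setting up the induction)} The construction has $J$ cycles, indexed by $j=0\ldots J-1$. Cycle $j$ applies Lemma \ref{lem_row} to the shared rows at the steps $q=3j,3j+1,3j+2$, and then once to each dedicated row. All perturbations are added according to (\ref{add}). So the matrix field entering the lemma is $B^a-2\nabla^2v^a$, where $v^a$ is the current value of the component being used.

Let $\Sigma$ be the sum of the constant matrices $(h\Lambda_l)^2e_l\otimes e_l$ produced by all these applications. It does not depend on $E$ or $B$. At any moment, the \emph{error} is $E$, plus the part of $\Sigma$ produced so far, minus the current $\Q_B(v,w)$. An application of the lemma subtracts from the error the chosen row and the remainder $R$.

We split each symmetric matrix into three parts. The \emph{dedicated part} consists of the entries with at least one dedicated index. The \emph{shared part} consists of the remaining entries with at least one shared index. The \emph{idle part} consists of the entries with two idle indices. Idle parts are never corrected.

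Put $n=4p+3$. The remainders created by the dedicated rows in cycle $j$ are set aside until cycle $j+n$. Let $Z^j$ be the term released at the beginning of cycle $j$. Thus $Z^0=E$ and $Z^j=0$ for $0<j<n$. We will show that:
\begin{equation}\label{Z}
Z^j\in\T(S^j,F^{j-1}).
\end{equation}
For $j=0$ this holds if $c\geq 9p+3$. We will also show that, just before step $q$, the shared part $Y^q$ of the error which is not set aside satisfies:
\begin{equation}\label{Y}
Y^q\in\T(s^q,\Lambda^{q-1}).
\end{equation}
Adding the shared part of $Z^j$ to $Y^{3j}$ preserves (\ref{Y}), by (\ref{Z}) and (\ref{compare}).

\medskip

{\bf 3. (Correcting the shared rows)} At step $q$ we apply Lemma \ref{lem_row} with $l=l_q$, $h=h_q$, $\Lambda=\Lambda^q$ and the above $\tau$. We apply it to the row $l_q$ of $Y^q$, in the component $v^1$ if $q$ is even and $v^2$ if $q$ is odd.

The entry $(l_q,i)$ of $Y^q$ has size:
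$$s^q_{l_q}s^q_i\leq L^{-1}(h_q\Lambda^q_{l_q})(h_q\Lambda^q_i),$$
and its frequency is at most $(\Lambda^q)'$ by (\ref{mono1}). This is the first hypothesis of the lemma.

The earlier perturbations of the same component were made at the steps $q-2,q-4,\ldots$. By (\ref{hess}), (\ref{mono1}) and (\ref{mono2}), their Hessians belong to $\T(h_q^{1/2}\Lambda^q,(\Lambda^q)')$. The same is true of $B^1$ and $B^2$ if $c=c(p)$ is large, since by monotonicity it suffices to check this at $q=0,1$. So the second hypothesis holds too.

We obtain a remainder $R\in\T(h_q(\Lambda^q)',\Lambda^q)$, whose shared part is in $\T(s^{q+1},\Lambda^q)$ by step 1. What is left of $Y^q$ has no entries in the row $l_q$ or in the dedicated rows, so it lies in the same class. This proves (\ref{Y}) at $q+1$. For $3j\leq q\leq 3j+2$, the dedicated and idle parts of $R$ belong to $\T(S^j,F^{j+1})$, by (\ref{compare}).

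\medskip

{\bf 4. (Correcting the dedicated rows)} Let $X^j$ be the sum of the dedicated parts of $Z^j$ and of the three error terms $-R$ from the steps $3j,3j+1,3j+2$. Then $X^j\in\T(S^j,F^{j+1})$. Write $X^j=\sum_{a=4}^mX^j_a$, assigning each entry to its smallest dedicated index, so that $X^j_a$ vanishes outside the row $a$. Put:
$$\kappa\doteq L^{-3p(n-1)},\qquad\bar\tau\doteq L^{-6pn-1}.$$
For each dedicated $a$ we apply Lemma \ref{lem_row} to $X^j_a$, in the component $v^{a-1}$. We take $l=a$, the ratio $\bar\tau$ in place of $\tau$, the height $h=\kappa H_{j+1}$, and the frequency $\Lambda$ obtained from $F^{j+1}$ by dividing its entry $a$ by $\bar\tau$. Thus $\Lambda'=F^{j+1}$ and $h\Lambda'=\kappa S^{j+1}$.

The first hypothesis of the lemma holds because, for every $i$:
$$(h\Lambda_a)(h\Lambda_i)\geq\frac{\kappa^2}{\bar\tau}S_a^{j+1}S_i^{j+1}=L^{6p+1}S_a^{j+1}S_i^{j+1}\geq L\,S_a^jS_i^j.$$
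The component $v^{a-1}$ has only been perturbed by the same operation in earlier cycles. From one cycle to the next, $h^{1/2}\Lambda$ increases and each entry of $\Lambda$ is multiplied by at least $L$. So the earlier Hessians satisfy the second hypothesis. So does $B^{a-1}$ if $c=c(p)$ is large, since it suffices to check this at $j=0$.

The remainder belongs to $\T(\kappa S^{j+1},\Lambda)$. We have $\kappa S^{j+1}\leq S^{j+n}$. We also have $\Lambda\leq F^{j+n-1}$, because the choice $n=4p+3$ gives:
$$6pn+1=24p^2+18p+1\leq 24p^2+18p+3=(6p+3)(n-2).$$
Defining $Z^{j+n}$ as minus the sum of these remainders, we obtain (\ref{Z}) at $j+n$.

\medskip

{\bf 5. (End of proof)} After $J$ cycles, the error consists of $Y^{3J}$, the terms $Z^j$ with $J\leq j<J+n$, and the idle parts. All of them belong to $\T(S^J,F^{J+n})$, because the idle entries of $S^J$ equal $1$. Since $F^{J+n}\leq L^{(9p+3)n}F^J$, the first claim in (\ref{pipe}) follows.

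In each component, both $h^{1/2}\Lambda$ and $\Lambda$ increase along the successive perturbations. Their last values exceed $H_J^{1/2}F^J$ and $F^J$ by at most a power of $L$ that depends only on $p$. By (\ref{hess}), this gives the second claim. Finally, all heights are at most $1$, and all the numbers $(h\Lambda_l)^2$ are at most $\max\{L^2,\kappa^2/\bar\tau^2\}$. These facts give the bounds on $v$ and $\Sigma$.
\end{proof}

\noindent We now remove the smallness assumptions, at a cost independent of $J$.

\begin{proposition}\label{prop_round}
There is $c_1=c_1(p,d)$ such that the following holds for every $J\geq 1$. Let $D,B^1,\ldots,B^k\in\T(\one,\one)$, with $|D-\Id|\leq r_0$. Put:
$$s\doteq L^{-1/2}S^J,\qquad h\doteq L^{-c_1}H_J,\qquad\Lambda\doteq s/h.$$
Then there exist $v,w$ with $|v|\leq C/L$ and:
\begin{align*}
&L\big(D-\Q_B(v,w)-\mathrm{diag}(s_1^2,\ldots,s_d^2)\big)\in\T(s,\Lambda),\\
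&\nabla^2v^a,\;B^a\in\T(h^{1/2}\Lambda,\Lambda)\quad\mbox{ for all }a=1\ldots k.
\end{align*}
\end{proposition}

\begin{proof}
Let $c$ and $\Sigma$ be as in Proposition \ref{prop_pipe}, and put $\eta=L^{-c-1}$. The field:
$$D'\doteq D-\mathrm{diag}(s_i^2)-\eta^2\Sigma$$
differs from $D$ by a constant matrix of size $O(1/L)$. We apply Lemma \ref{lem_start} to $D'$, using the first component of $v$. This gives $(v_0,w_0)$ with:
$$E\doteq D'-\Q_B(v_0,w_0)\in\Sc(\eta^2,\lambda_*\one),\qquad B'\doteq B-2\nabla^2v_0\in\Sc(\lambda_*,\lambda_*\one).$$
Let $\lambda=\lambda_*L^c/\eta$, and rescale with height $\eta/\lambda$ and frequency $\lambda\one$. This divides $E$ by $\eta^2$ and $B'$ by $\eta\lambda$, and the rescaled fields satisfy the hypotheses of Proposition \ref{prop_pipe}. Scaling its conclusion back, we find $(v_1,w_1)$ with $|v_1|\leq C\eta/\lambda$ and:
\begin{align*}
&\eta^2\Sigma+E-\Q_{B'}(v_1,w_1)\in\T(\eta S^J,\lambda L^cF^J),\\
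&\nabla^2v_1^a\in\T\big((\eta\lambda)^{1/2}L^cH_J^{1/2}F^J,\lambda L^cF^J\big).
\end{align*}
Let $(v,w)$ be the sum of the two pairs in the sense of (\ref{add}). The first field displayed above then equals $D-\Q_B(v,w)-\mathrm{diag}(s_i^2)$, and $\eta S^J\leq L^{-1/2}s$.

It remains to note that $\Lambda=L^{c_1-1/2}F^J$ and $h^{1/2}\Lambda=L^{(c_1-1)/2}H_J^{1/2}F^J$, where $F^J\geq\one$ and $H_J^{1/2}F^J\geq\one$. Since $\lambda$ and $\lambda_*$ are powers of $L$ depending only on $p$ and $d$, all claims hold for a large $c_1=c_1(p,d)$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm_stage}.}
Apply Proposition \ref{prop_round}, and rescale with its height $h$ and frequency $\Lambda$. The new defect $D-\Q_B(v,w)$ becomes a field in $\T(\one,\one)$ equal to $\Id+O(1/L)$. The new fields $B^a-2\nabla^2v^a$ also become elements of $\T(\one,\one)$. Hence the proposition can be applied again.

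We apply it $dN$ times, where $N$ is an integer, shifting the roles of the coordinates cyclically each time. In any $d$ consecutive applications, each coordinate is non-idle exactly $m$ times. Put:
$$b\doteq(9p+3)J+c_1,\qquad K\doteq L^{6pJmN}.$$
After $t$ applications, the composed rescaling has height $L^{-bt}$, and each entry of its slope is at most $L^{-3pJm\lfloor t/d\rfloor-t/2}$.

Let $(v,w)$ be the sum of all perturbations in the sense of (\ref{add}), written in the original variables. Taking $t=dN$, we obtain:
$$|D-\Q_B(v,w)|\leq CK^{-1}L^{-dN}\leq K^{-1}.$$
The Hessian of the $t$-th perturbation is bounded by a constant times the largest squared slope divided by the height, both taken after $t$ applications. So it is at most $CL^{6pJm}L^{(b-6pJm/d)t}$. This increases with $t$, and therefore:
$$|\nabla^2v|\leq CK^{\gamma_1},\qquad\gamma_1\doteq\frac{d\big((9p+3)J+c_1\big)}{6pJm}-1+\frac1N.$$
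Choosing first $p$, and then $J$ and $N$ large, we make $\gamma_1$ as close to $\frac{3d}{2m}-1=\gamma_0$ as we wish. In particular we can arrange $\gamma_1<\gamma$.

With $p,J,N$ fixed, only a finite number $N_0$ of derivatives of $D$ and $B$ have been used. Also $|v|\leq C/L$, and $\|v\|_2+\|w\|_2$ is bounded by a power of $L$. As $L$ is an arbitrary large real number, so is $K$, and the theorem follows. \qed

\section{The Nash--Kuiper scheme and a proof of Theorem \ref{th_final}}\label{sec_NK}

We use two classical results. The first is the theorem of Nash and Kuiper \cite{Nash1, Kuiper}. On a closed manifold with a continuous metric, a strictly short immersion (embedding) of positive codimension is a uniform limit of $\mathcal{C}^1$ isometric immersions (embeddings).

The second is Ostrand's theorem \cite{Ostrand}. Given an open cover of $M$ and an integer $P>d$, there are $P$ finite families of open sets refining the cover, with the following properties. The sets in each family have pairwise disjoint closures, and any $d+1$ of the families together cover $M$.

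\medskip

\noindent{\bf Proof of Theorem \ref{th_final}.}

{\bf 1. (Exponents, cut-offs and weights)} By (\ref{range}), we may fix $\gamma>\gamma'>\gamma_0$ and an integer $P>d$ with:
\begin{equation}\label{choice}
\alpha(2\gamma+1)<1-\frac dP,\qquad\beta(2\gamma+1)\geq 2.
\end{equation}
Fix a smooth metric $\bar g$, used to measure tensors and Hessians on $M$. Fix also a finite atlas of balls in which $|\bar g-\Id|\leq r_0/4$.

Ostrand's theorem, applied to a cover by slightly smaller balls, gives compact sets $Z_0,\ldots,Z_{P-1}$. Each is a finite disjoint union of compact subsets of charts, and each point of $M$ lies outside at most $d$ of them. Choose smooth functions $\psi_j,\chi_j,\tilde\chi_j:M\to[0,1]$ such that:
$$\psi_j=1\mbox{ on }Z_j,\qquad\chi_j=1\mbox{ on }\mathrm{supp}\,\psi_j,\qquad\tilde\chi_j=1\mbox{ near }\mathrm{supp}\,\chi_j.$$
We require that $\mathrm{supp}\,\tilde\chi_j$ is still a finite disjoint union of compact subsets of charts. Extend the three sequences $P$-periodically in $j$.

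Given parameters $r,K,\delta,\mu_0$, define $\mu_q=\mu_0K^{(\gamma+1/2)q}$ and the functions:
$$\rho_0=\delta,\quad\rho_{q+1}=\rho_q\Big(1-\chi_q^2+\frac{\chi_q^2}K\Big),\qquad\varepsilon_0=r,\quad\varepsilon_{q+1}=(1-\psi_q)\varepsilon_q+r.$$
Any product of $d+1$ consecutive factors $1-\psi_q$ vanishes. So $\varepsilon_q\leq(d+1)r$, and the functions $\varepsilon_q$ are uniformly Lipschitz. Furthermore:
\begin{equation}\label{rho}
\delta K^{-q}\leq\rho_q\leq\delta K^{-(P-d)\lfloor q/P\rfloor},\qquad|\nabla^i\rho_q|\leq C_{K,i}(1+q)^i\rho_q.
\end{equation}

We will choose, in this order: a small $r$, a large $\sigma$, a large $K$, a small $\delta$, an initial immersion $u_0$, and a large $\mu_0$. The constants $C$ depend on none of these, while $C_K$ may depend on $r,\sigma,K$. We write $o(1)$ for quantities that become arbitrarily small, uniformly in $q$, when $\delta$ is small and then $\mu_0$ is large. By (\ref{choice}) and (\ref{rho}):
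\begin{equation}\label{small}
C_K\Big(\rho_q^{1/2}+\frac{(1+q)^2}{\rho_q^{1/2}\mu_q}+\frac{\mu_q^{-\beta}}{\rho_q}\Big)=o(1).
\end{equation}

\medskip

{\bf 2. (Setting up the induction)} We construct smooth immersions $u_q$ such that:
\begin{equation}\label{ind}
E_q\doteq g-u_q^*e-\rho_q\bar g\quad\mbox{satisfies}\quad|E_q|\leq\varepsilon_q\rho_q,\qquad\mbox{and}\quad|\nabla^2u_q|\leq\rho_q^{1/2}\mu_q,
\end{equation}
together with:
\begin{equation}\label{incr}
\mu_q|u_{q+1}-u_q|+|\nabla u_{q+1}-\nabla u_q|\leq C_K\rho_q^{1/2}.
\end{equation}
For small $\delta$, the map $\underline u$ is strictly short for $g-\delta\bar g$. We apply the Nash--Kuiper theorem to this metric and approximate the result in $\mathcal{C}^1$ by a smooth map. This gives $u_0$ with $\|u_0-\underline u\|_0\leq\epsilon/2$ and $|E_0|\leq r\delta$, which is an embedding if $\underline u$ is. The Hessian bound in (\ref{ind}) holds once $\mu_0$ is large. On each chart we fix a smooth orthonormal normal frame of $u_0$.

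Assume that $u_0,\ldots,u_q$ have been constructed. By (\ref{rho}) and (\ref{incr}), we have $|\nabla u_q-\nabla u_0|=o(1)$. Outside $\mathrm{supp}\,\tilde\chi_q$ we set $u_{q+1}=u_q$. We treat the pieces of this support separately, each in its own chart, and we drop the index $q$. By (\ref{small}), the Christoffel symbols of $\bar g$ do not affect the Hessian estimates.

\medskip

{\bf 3. (Mollification)} Let $\lambda=\sigma\mu$, and mollify at scale $1/\lambda$. On balls of this radius, $\rho$ varies by a factor $1+o(1)$. Lemma \ref{lem_stima} gives:
\begin{equation}\label{moll}
\lambda|u^\flat-u|+|\nabla u^\flat-\nabla u|\leq\frac C\sigma\rho^{1/2},\qquad|\nabla^{i+2}u^\flat|\leq\frac{C}\sigma\rho^{1/2}\lambda^{i+1}.
\end{equation}
Here and below, $i$ ranges up to the integer $N_0$ given by Theorem \ref{thm_stage} for the exponent $\gamma'$. Define:
$$\hat E\doteq g^\flat-(u^\flat)^*e-\rho\bar g=E^\flat+\big((\rho\bar g)^\flat-\rho\bar g\big)+\big((u^*e)^\flat-(u^\flat)^*e\big).$$
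The commutator estimate and (\ref{ind}) imply:
\begin{equation}\label{Ehat}
|\hat E|\leq\Big(\varepsilon+\frac C{\sigma^2}+o(1)\Big)\rho,\qquad|\nabla^i\hat E|\leq C\lambda^i\rho.
\end{equation}
Set $\bar u=u+\tilde\chi(u^\flat-u)$, so that $|\nabla^2\bar u|\leq C\rho^{1/2}\mu$. By (\ref{small}) and (\ref{moll}):
$$\bar u^*e=(1-\tilde\chi)\,u^*e+\tilde\chi\,(u^\flat)^*e-\tilde\chi(1-\tilde\chi)\,(u^\flat-u)^*e+o(1)\rho.$$
Also $g-g^\flat=o(1)\rho$. Consequently $\bar E\doteq g-\bar u^*e-\rho\bar g$ satisfies:
\begin{equation}\label{Ebar}
|\bar E|\leq\Big(\varepsilon+\frac C{\sigma^2}+o(1)\Big)\rho.
\end{equation}
Near $\mathrm{supp}\,\chi$ we have $\bar u=u^\flat$ and $\bar E=\hat E+o(1)\rho$.

\medskip

{\bf 4. (Applying the stage)} Project the fixed normal frame of $u_0$ onto the normal spaces of $u^\flat$, and orthonormalize it. This is possible since $\nabla u^\flat-\nabla u_0=o(1)$. The resulting frame $\nu^1,\ldots,\nu^k$ is a fixed smooth function of $\nabla u^\flat$ and of the frame of $u_0$. So is the field $T\doteq\nabla u^\flat\big((\nabla u^\flat)^T\nabla u^\flat\big)^{-1}$. For large $\mu_0$, the derivatives of the frame of $u_0$ are negligible, and (\ref{moll}) gives:
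\begin{equation}\label{frame}
|\nabla^i\nu^a|+|\nabla^iT|\leq C\rho^{1/2}\lambda^i\quad\mbox{ for }i\geq 1.
\end{equation}
Near $\mathrm{supp}\,\chi$, define:
$$D\doteq\Big(1-\frac1K\Big)\bar g+\frac{\hat E}\rho,\qquad B^a\doteq-\frac{2\langle\nabla^2u^\flat,\nu^a\rangle}{\rho^{1/2}\lambda}.$$
Regard these as functions of $y=\lambda x$. By (\ref{rho}) and (\ref{moll})--(\ref{frame}), their $\mathcal{C}^{N_0}$ norms are bounded by a constant $C$. Moreover $|B|\leq C/\sigma$, and $|D-\Id|\leq r_0$ if $r$ is small and $\sigma,K$ are large.

We apply Theorem \ref{thm_stage} with the exponent $\gamma'$ and with $2K/r$ in place of $K$. With the resulting $v,w$ evaluated at $y=\lambda x$, we set:
$$u_{q+1}\doteq\bar u+\phi,\qquad\phi\doteq\frac{\chi\rho^{1/2}}\lambda\sum_av^a\nu^a+\frac{\chi^2\rho}{2\lambda}\,Tw.$$
From (\ref{small}) and (\ref{frame}) we get:
$$\nabla\phi=\chi\rho^{1/2}\sum_a\nu^a\otimes\nabla_yv^a+O(C_K\rho),\qquad|\nabla^2\phi|\leq C\rho^{1/2}\lambda\big((2K/r)^{\gamma'}+o(1)\big).$$
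Together with (\ref{moll}), this proves (\ref{incr}). Since $\rho_{q+1}^{1/2}\mu_{q+1}\geq K^\gamma\rho^{1/2}\mu$ and $\gamma'<\gamma$, it also proves the Hessian bound in (\ref{ind}) at $q+1$, for large $K$.

\medskip

{\bf 5. (The new defect)} We have $(\nabla u^\flat)^T\phi=\chi^2\rho\,w/(2\lambda)$. Therefore:
\begin{align*}
2\,\sym\big((\nabla u^\flat)^T\nabla\phi\big)&=2\,\sym\nabla\big((\nabla u^\flat)^T\phi\big)-2\langle\nabla^2u^\flat,\phi\rangle\\
&=\chi^2\rho\,\sym\nabla_yw+\chi\rho\sum_av^aB^a+o(1)\rho.
\end{align*}
Also $(\nabla\phi)^T\nabla\phi=\chi^2\rho(\nabla_yv)^T\nabla_yv+o(1)\rho$. Adding the two identities yields:
$$u_{q+1}^*e-\bar u^*e=\chi^2\rho\,\Q_B(v,w)+\chi(1-\chi)\rho\sum_av^aB^a+o(1)\rho.$$
By the definitions of $D$ and $\rho_{q+1}$, it follows that:
$$E_{q+1}=(1-\chi^2)\bar E+\chi^2\rho\big(D-\Q_B(v,w)\big)-\chi(1-\chi)\rho\sum_av^aB^a+o(1)\rho.$$
We now use (\ref{Ebar}), the bounds $|v|\leq 1$ and $|B|\leq C/\sigma$, and Theorem \ref{thm_stage}. Since the norms in the chart and on $M$ are comparable, we may assume that the stage error is at most $r/(2K)$ in the latter; this only changes the factor $2/r$ in step 4 by a constant. We obtain:
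$$|E_{q+1}|\leq(1-\chi^2)\rho\Big(\varepsilon+\frac C\sigma\Big)+\frac r2\cdot\frac{\chi^2\rho}K+o(1)\rho.$$
Choose $\sigma$ with $C/\sigma\leq r/2$. We have $\rho\leq K\rho_{q+1}$. We also have $(1-\chi^2)\rho\leq(1-\psi)\rho_{q+1}$, because $\chi=1$ wherever $\psi\neq 0$. Thus:
$$|E_{q+1}|\leq\Big((1-\psi)\varepsilon+\frac r2+o(1)\Big)\rho_{q+1}\leq\varepsilon_{q+1}\rho_{q+1}.$$
Outside $\mathrm{supp}\,\tilde\chi$ the bounds (\ref{ind}) persist trivially. The induction is complete.

\medskip

{\bf 6. (End of proof)} Interpolating between (\ref{incr}) and the Hessian bounds, and using (\ref{rho}), we get:
$$\|u_{q+1}-u_q\|_{1,\alpha}\leq C_K\|\rho_q\|_0^{1/2}\mu_q^\alpha\leq C_K\delta^{1/2}\mu_0^\alpha\,K^{\frac q2\left(\alpha(2\gamma+1)-1+\frac dP\right)}.$$
This is summable by (\ref{choice}). So $u_q$ converges in $\mathcal{C}^{1,\alpha}$ to a map $u$, and $u^*e=g$ by (\ref{ind}). By (\ref{incr}):
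$$\|u-u_0\|_0\leq\frac{C_K}{\mu_0},\qquad\|\nabla u-\nabla u_0\|_0\leq C_K\delta^{1/2}.$$
In particular $\|u-\underline u\|_0\leq\epsilon$ for large $\mu_0$.

Assume finally that $u_0$ is an embedding. We have $u_0^*e\geq g/2$, and $\nabla u_0$ is uniformly continuous. For small $\delta$, the second bound above therefore shows that $u$ is injective on all balls of some radius which depends on $u_0$ but not on $\mu_0$. Points at a larger distance have images under $u_0$ that are separated by a fixed positive amount. By the first bound, they have distinct images under $u$ when $\mu_0$ is large. Hence $u$ is an embedding. \qed

\section{Extension to the Monge--Amp\`ere system}\label{sec_MA}

\noindent{\bf Proof of Theorem \ref{th_MA}.}
After doubling $w$ and $A$, the system reads $\Q_0(v,w)=A$. The data extend to a neighbourhood $\omega'$ of $\bar\omega$, on whose closure the strict inequality persists. Choose $\gamma>\gamma'>\gamma_0$ with $\alpha(2\gamma+1)<1$ and $\beta(2\gamma+1)\geq 2$. Take a small $r$, then large $\sigma$ and $K$, and put $\delta_q=\delta K^{-q}$ and $\mu_q=\mu_0K^{(\gamma+1/2)q}$.

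By \cite[Theorem 1.1]{lew_conv}, in every codimension a strict $\mathcal{C}^1$ subsolution is a uniform limit of $\mathcal{C}^1$ solutions. We apply this to $A-\delta\,\Id$ with small $\delta$, and smooth the result. This gives $(v_0,w_0)$, as close to $(v,w)$ as we wish, satisfying the case $q=0$ of:
\begin{equation}\label{indMA}
|A-\delta_q\Id-\Q_0(v_q,w_q)|\leq r\delta_q,\qquad|\nabla^2v_q|\leq\delta_q^{1/2}\mu_q,
\end{equation}
once $\mu_0$ is large. We require (\ref{indMA}) on the neighbourhood of $\bar\omega$ of radius $2\sum_{j\geq q}\mu_j^{-1}$, which lies in $\omega'$ for large $\mu_0$.

Given $(v_q,w_q)$, mollify at scale $1/\lambda$ with $\lambda=\sigma\mu_q$, and put:
$$D\doteq\frac{A^\flat-\delta_{q+1}\Id-\Q_0(v_q^\flat,w_q^\flat)}{\delta_q},\qquad B\doteq-\frac{2\nabla^2v_q^\flat}{\delta_q^{1/2}\lambda}.$$
By Lemma \ref{lem_stima}, as functions of $y=\lambda x$ these fields satisfy the hypotheses of Theorem \ref{thm_stage}, with $C_0$ independent of $q$ and $K$. Let $(v',w')$ be given by that theorem for the exponent $\gamma'$ and with $2K/r$ in place of $K$. Define:
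\begin{align*}
v_{q+1}&\doteq v_q^\flat+\frac{\delta_q^{1/2}}\lambda v'(\lambda x),\\
w_{q+1}&\doteq w_q^\flat+\frac{\delta_q}\lambda w'(\lambda x)-\frac{2\delta_q^{1/2}}\lambda\sum_av'^a(\lambda x)\nabla(v_q^a)^\flat.
\end{align*}
By (\ref{add}) and (\ref{scale}):
$$A-\delta_{q+1}\Id-\Q_0(v_{q+1},w_{q+1})=(A-A^\flat)+\delta_q\big(D-\Q_B(v',w')\big).$$
Both terms are at most $r\delta_{q+1}/2$ when $\mu_0$ is large. The Hessian bound in (\ref{indMA}) at $q+1$ follows from $\gamma'<\gamma$.

In what follows, $C_K$ may also depend on $\|\nabla v_0\|_0$, but not on $q$ or $\mu_0$. The increments of $\nabla v_q$ are bounded by $C_K\delta_q^{1/2}$, so $\nabla v_q$ is uniformly bounded. Hence:
$$\|\nabla^2w_{q+1}\|_0\leq\|\nabla^2w_q\|_0+C_K\delta_q^{1/2}\mu_q,$$
and summing the geometric series gives $\|\nabla^2w_q\|_0\leq C_K\delta_q^{1/2}\mu_q$. Consequently, the derivatives of order $i=0,1,2$ of $v_{q+1}-v_q$ and $w_{q+1}-w_q$ are bounded by $C_K\delta_q^{1/2}\mu_q^{i-1}$. Since $\alpha(2\gamma+1)<1$, both sequences converge in $\mathcal{C}^{1,\alpha}(\bar\omega)$. By (\ref{indMA}) the limit is a solution, and its uniform distance from $(v_0,w_0)$ is at most $C_K/\mu_0$. \qed

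\end{document}
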